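\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title[Marked length spectrum rigidity and conformally flat metrics]{Marked length spectrum rigidity and volume comparison for conformally flat metrics with negative Schouten tensor}
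\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burns and Katok conjectured that a closed negatively curved manifold is determined by its marked length spectrum (MLS). Croke, Dairbekov and Sharafutdinov conjectured that a metric with larger MLS has larger volume. We prove both statements, in every dimension $n\geq 3$, for an open set of reference metrics containing all locally conformally flat metrics with negative Schouten tensor. These metrics can have arbitrarily bad curvature pinching, and the second metric need not be close or conformal to the first. The method also covers all $1/4$-pinched metrics in dimensions $3\le n\le 8$. The volume inequality is stable, so that the volume and finitely many lengths approximately determine the metric.
\end{abstract}

\maketitle

\section{Introduction}

The marked length spectrum $\cL_g$ of a closed Riemannian manifold $(M,g)$ records the least length of a loop in each free homotopy class. The Burns--Katok conjecture \cite{BK} predicts that two negatively curved metrics with the same marked length spectrum are isometric. It holds for surfaces \cite{Otal90,Croke}, when one metric is locally symmetric \cite{Ham,BCG}, and when the two metrics are conformal \cite{Katok} or $C^k$-close \cite{GL} to each other.

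A companion conjecture of Croke, Dairbekov and Sharafutdinov \cite{CDS} concerns inequalities. It predicts that, in negative curvature, $\cL_g\geq\cL_{g_0}$ implies $\Vol(g)\geq\Vol(g_0)$, with equality only for isometric metrics. This is known in the same situations \cite{CD,BCG,GL}. For surfaces, the inequality needs no curvature assumption on $g$ \cite{CS}. Butt \cite{ButtQ,Butt} proved quantitative forms of rigidity for surfaces and for locally symmetric metrics, and showed that finitely many closed geodesics approximately determine the metric in these cases.

In dimension at least 3, each of these rigidity theorems assumes either that $g_0$ is locally symmetric or that $g$ is already closely related to $g_0$. In this paper we prove both conjectures, and a finite version of the second, for a class of reference metrics $g_0$ of variable curvature. The class is defined by a pointwise condition which puts no bound on the pinching. The conjectures remain open for general $g_0$.

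\subsection{Statement of the main result}
All manifolds are smooth and connected. Let $(N,g_0)$ be a closed negatively curved manifold of dimension $n\geq3$. We compare it with manifolds of the following kind, on whose curvature nothing is assumed.

\begin{hyp}\label{hyp}
The Riemannian manifold $(M,g)$ is closed of dimension $n$, the map $f:M\to N$ is a homotopy equivalence, and
\[ \cL_g(\gamma)\geq \cL_{g_0}(f_*\gamma)\qquad\text{for all }\gamma\in\Gamma:=\pi_1(M). \]
\end{hyp}

The \emph{Schouten tensor} of a metric $h$ is
$\frac1{n-2}\big(\mathrm{Ric}-\frac{\mathrm{Scal}}{2(n-1)}h\big)$.
If $h$ is locally conformally flat, the sectional curvature of a plane is the trace of this tensor on the plane. In that case, a negative Schouten tensor gives negative curvature. For a linear map $T$ between Euclidean $n$-spaces, $|T|$ denotes its Hilbert--Schmidt norm and $\dis(T)$ its distance to the set of linear isometries.

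\begin{thm}\label{main}
Let $(N,g_1)$ be a closed locally conformally flat manifold of dimension $n\geq3$ with negative definite Schouten tensor. Then $g_1$ has a neighborhood $\mathcal U$, in the space of all Riemannian metrics with the $C^\infty$ topology, such that the following holds for each $g_0\in\mathcal U$.

There is $C=C(g_0)>0$ such that, whenever $(M,g)$ and $f$ satisfy Hypothesis \ref{hyp}, there is a smooth map $F:M\to N$ homotopic to $f$ with
\begin{equation}\label{stab}
\int_M \dis(dF)^2\,d\mathrm{vol}_g\leq C\big(\Vol(M,g)-\Vol(N,g_0)\big).
\end{equation}
In particular $\Vol(M,g)\geq\Vol(N,g_0)$. Equality holds if and only if $f$ is homotopic to an isometry.
\end{thm}

\begin{rem}\label{examples}
If $h$ is hyperbolic, then $g_1=e^{2\phi}h$ has negative Schouten tensor exactly when
\[ \Hess\phi-d\phi\otimes d\phi+\tfrac12(1+|d\phi|^2)h>0 .\]
This does not bound $\Hess\phi$ from above. For instance, take $\phi=\eps\chi\sqrt{s^2+r^2}$, where $r$ is the distance to a point and $\chi$ is a cutoff function supported in a convex ball about that point and equal to 1 near it. For a fixed small $\eps$ the condition holds for all $s\in(0,1]$. The curvature equals $-1$ outside the ball, and at the center it tends to $-\infty$ as $s\to0$. So on every closed hyperbolic manifold of dimension at least 3, the theorem applies to open sets of metrics with arbitrarily bad pinching.
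\end{rem}

A variant of the last step of the proof replaces conformal flatness by pinching, in low dimensions.

\begin{thm}\label{pinched}
The conclusion of Theorem \ref{main} holds for every closed manifold $(N,g_0)$ of dimension $3\leq n\leq8$ with sectional curvatures in $[-4\lambda^2,-\lambda^2]$ for some $\lambda>0$.
\end{thm}

\begin{rem}
The closest earlier work is that of Burago and Ivanov \cite{BI10,BI13}, extended by Ruan \cite{Ruan}. They show that compact regions close to flat or to negatively curved symmetric ones are minimal fillings. As in those papers and in \cite{BCG}, we define a volume non-increasing map implicitly, by a barycenter equation. The average over the unit sphere and the use of Bessel's inequality come from \cite{BI10}. The ingredients which let us move far from constant curvature are the medians of Section \ref{medians} and the conformal charts of Section \ref{conformal}.
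\end{rem}

\subsection{Applications to rigidity}
Hamenst\"adt \cite{Ham} showed that negatively curved metrics with equal marked length spectra have equal volumes if one of them has $C^1$ Anosov splitting. We cannot assume this regularity, so we prove the equality without it (Proposition \ref{volume}). The equality case of the theorems then gives the following.

\begin{cor}\label{rigidity}
Let $(N,g_0)$ be as in Theorem \ref{main} or Theorem \ref{pinched}. Let $(M,g)$ be any closed negatively curved manifold, and let $f:M\to N$ be a homotopy equivalence with $\cL_g=\cL_{g_0}\circ f_*$. Then $f$ is homotopic to an isometry.
\end{cor}

The next corollary addresses the question of \cite{Butt} for these metrics. It uses the volume as one additional datum, but requires no curvature bound on $g$.

\begin{cor}\label{finite}
Let $(N,g_0)$ be as in Theorem \ref{main} or Theorem \ref{pinched}. There is $C=C(g_0)$ with the following property. Let $(M,g)$ be a closed $n$-manifold of diameter at most $D$, and let $f:M\to N$ be a homotopy equivalence. Let $0\leq\eps\leq1$ and $L\geq 8D+1$, and suppose
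\[ \cL_{g_0}(f_*\gamma)\leq(1+\eps)\cL_g(\gamma)\qquad\text{whenever }\cL_g(\gamma)\leq L .\]
Put $\tilde\eps=\eps+(D+1)/L$. Then $\Vol(M)\geq(1-C\tilde\eps)\Vol(N)$. If also $\Vol(M)\leq(1+\tilde\eps)\Vol(N)$, then $f$ is homotopic to a smooth map $F$ with $\int_M\dis(dF)^2\leq C\tilde\eps\Vol(N)$.
\end{cor}

\subsection{Structure of the paper}
Section \ref{proof} reduces both theorems to two propositions, and deduces Corollary \ref{finite}. The first proposition turns Hypothesis \ref{hyp} into a family of vector fields on $\tilde N$, and is proved in Section \ref{medians}. The second is a determinant estimate which involves only $g_0$. It is proved in Section \ref{conformal} for Theorem \ref{main} and in Section \ref{pinchedsection} for Theorem \ref{pinched}. Section \ref{volumesection} proves the equality of volumes used in Corollary \ref{rigidity}.

\section{Proof of main theorem}\label{proof}

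Write $X=\tilde N$ and $Y=\tilde M$. Let $\Gamma$ act on both, and let $\tilde f:Y\to X$ be an equivariant lift of $f$. We denote by $S_y$ the unit sphere of $T_yX$ and by $dv$ its uniform probability measure. The letters $c,C$ denote positive constants which may change from line to line.

The idea is to treat $x\in Y$ as a generalized point of $X$, at which every bounded Lipschitz function on $X$ has a value. Given a chart $X\to T_yX$ centered at $y$, we evaluate its linear coordinates at $x$. This produces a function on $S_y$, whose linear part is a vector $W(x,y)\in T_yX$. (For the support function of a convex body, this vector is the Steiner point.) We would like to define $F$ by $W(x,F(x))=0$, so that $dF=A^{-1}B$ with $A=-\nabla_yW$ and $B=d_xW$. Bessel's inequality gives $|\det B|\leq1$. The difficulty is to choose the charts so that $\det A\geq1$.

\begin{defn}\label{charts}
Let $(y,z)\mapsto\Theta_y(z)\in T_yX$ be a smooth $\Gamma$-equivariant map on $X\times X$. Its \emph{jet} at $(y,z)$ is the triple
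\[ (Z,H,k)=\big(\Theta_y(z),\,-\nabla_y\Theta_y(z),\,\|d_z\Theta_y\|\big)\in T_yX\times\mathrm{End}(T_yX)\times\R, \]
where $\|\cdot\|$ is the operator norm. We call $\Theta$ a \emph{system of charts} if
\begin{enumerate}
\item the jets are bounded, and equal $(0,I,1)$ when $z=y$;
\item $|Z|\geq c\min(1,d(y,z))$;
\item $k\leq1$, and $k\to0$ uniformly as $d(y,z)\to\infty$.
\end{enumerate}
\end{defn}

The jets lie in a vector bundle over $X$. Let $\cJ$ be their closure in this bundle, and let $\cJ_y$ be its fiber over $y$. Then $\cJ/\Gamma$ is compact. Smoothness, (1) and (2) give
\begin{equation}\label{jetbound}
|H-I|+(1-k)\leq C|Z|\qquad\text{on }\cJ .
\end{equation}

\begin{defn}\label{admissible}
Put $\theta=1/2$ if $n\leq 8$ and $\theta=1/3$ otherwise. A probability measure $\mu$ on $S_y\times\cJ_y$ is \emph{admissible} if its first marginal is $dv$ and
\begin{equation}\label{adm}
\int\la Z,v\ra\la Z,e\ra\la v,e\ra\,d\mu\leq\frac{1-\theta}2\int|Z|^2\la v,e\ra^2\,d\mu\qquad\text{for all }e\in T_yX .
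\end{equation}
For any probability measure $\mu$ on $S_y\times\cJ_y$, set
\[ A_\mu e=n\int\la He,v\ra\, v\,d\mu,\qquad k_\mu=\Big(\int k^2\,d\mu\Big)^{1/2},\qquad Q_\mu=\int|Z|^2\,d\mu .\]
Let $\cK_{x,y}$ be the set of pairs $(A_\mu,B)$, where $\mu$ is admissible and $B:T_xY\to T_yX$ is linear with $|B|^2\leq nk_\mu^2$.
\end{defn}

Condition \eqref{adm} is closed and linear in $\mu$. Hence $\cK_{x,y}$ is compact and convex, and the set of all admissible measures is compact modulo $\Gamma$. We can now state the two propositions.

\begin{prop}\label{section}
Assume Hypothesis \ref{hyp}, and let $\Theta$ be a system of charts. There are a locally Lipschitz $\Gamma$-equivariant map $(x,y)\mapsto W(x,y)\in T_yX$, a number $R>0$, and a set $\mathcal E\subset Y\times X$ of full measure such that:
\begin{enumerate}
\item $|W(x,y)-\Theta_y(\tilde fx)|\leq\frac12|\Theta_y(\tilde fx)|$ whenever $d(\tilde fx,y)\geq R$;
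\item $W$ is differentiable on $\mathcal E$. If a sequence in $\mathcal E$ converges to a zero $(x,y)$ of $W$, then every limit of $(-\nabla_yW,d_xW)$ along it lies in $\cK_{x,y}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{determinant}
Let $g_0$ be as in Theorem \ref{main}, with $\mathcal U$ small enough, or as in Theorem \ref{pinched}. There are a system of charts and $c>0$ such that every admissible $\mu$ satisfies
\[ \det A_\mu>0\qquad\text{and}\qquad\det A_\mu\geq(1+cQ_\mu)\,k_\mu^n .\]
\end{prop}

Fix these charts for the rest of this section.

\begin{lem}\label{linear}
There are $c,C>0$, depending only on $g_0$, such that for all $(A,B)\in\cK_{x,y}$ the map $T=A^{-1}B$ satisfies $|T|\leq C$ and $|\det T|\leq1-c\dis(T)^2$.
\end{lem}

\begin{proof}
Write $A=A_\mu$ and $B=k_\mu B_1$ with $|B_1|^2\leq n$. By compactness $|A^{-1}|\leq C$, which bounds $T$. Let $s_i$ be the singular values of $B_1$. The inequality of arithmetic and geometric means gives $|\det B_1|\le1$ and
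\[ \dis(B_1)^2=\sum(s_i-1)^2\leq2\Big(n-\sum s_i\Big)\leq2n(1-|\det B_1|). \]
Since $n\int\la e,v\ra v\,dv=e$, inequality \eqref{jetbound} gives $|A-I|+(1-k_\mu)\leq CQ_\mu^{1/2}$. Hence $|T-B_1|^2\leq CQ_\mu$. As $Q_\mu$ is bounded, Proposition \ref{determinant} yields
\[ 1-|\det T|\geq\frac{cQ_\mu+1-|\det B_1|}{1+cQ_\mu}\geq c'\big(Q_\mu+\dis(B_1)^2\big)\geq c''\dis(T)^2 .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pinched}]
The set $\Omega=\{(x,y):d(\tilde fx,y)\leq R\}$ is compact modulo $\Gamma$. Mollify $W$ in local trivializations and glue with a fixed partition of unity on the quotient. We obtain smooth equivariant maps $W_j$ which converge to $W$ uniformly on $\Omega$.

Suppose $p_j\in\Omega$ is a zero of $W_j$ and $p_j\to p$. Then $W(p)=0$. Up to an error which tends to zero, the derivative of $W_j$ at $p_j$ is an average of derivatives of $W$ at points of $\mathcal E$ close to $p$. Since $\cK_p$ is convex, Proposition \ref{section}(2) shows that every limit of $(-\nabla_yW_j,d_xW_j)(p_j)$ lies in $\cK_p$.

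By compactness and Proposition \ref{determinant}, for large $j$ we have $\det(-\nabla_yW_j)>0$ at every zero of $W_j$ in $\Omega$. So all zeros of the vector field $W_j(x,\cdot)$ in the ball $B(\tilde fx,R)$ are nondegenerate, of index $(-1)^n$. On the boundary sphere, Proposition \ref{section}(1) shows that this field is homotopic, through nonvanishing fields, to $y\mapsto\Theta_y(\tilde fx)$. The latter has exactly one zero, and its index is $(-1)^n$. Hence $W_j(x,\cdot)$ has exactly one zero $\tilde F_j(x)$ in the ball.

By the implicit function theorem $\tilde F_j$ is smooth, with $d\tilde F_j=(-\nabla_yW_j)^{-1}d_xW_j$. It is equivariant, so it descends to a map $F_j:M\to N$ homotopic to $f$. Lemma \ref{linear} and the same compactness argument show that the $F_j$ are uniformly Lipschitz, and that
$|\det dF_j|\leq1-c\dis(dF_j)^2+o(1)$
uniformly on $M$. Each $F_j$ is surjective, since its degree modulo 2 is one. Therefore
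\[ \Vol(N)\leq\int_M|\det dF_j|\leq\Vol(M)-c\int_M\dis(dF_j)^2+o(1). \]
This proves $\Vol(M)\geq\Vol(N)$. If the inequality is strict, then \eqref{stab} holds for $F=F_j$ with $j$ large and $C=2/c$.

If the volumes are equal, then $\dis(dF_j)\to0$ in $L^2$. A subsequence of $F_j$ converges uniformly to a Lipschitz map $F$ homotopic to $f$. Its derivatives converge weakly, so $\|dF\|\leq1$ almost everywhere. A surjective 1-Lipschitz map between closed Riemannian $n$-manifolds of equal volume is an isometry (see \cite[Appendix C]{BCG} or \cite[Lemma 9.1]{BI10}). Thus $F$ is an isometry, and \eqref{stab} holds in this case too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We pass from short classes to all classes as Cantrell and Reyes do in \cite{CR}. By a theorem of Breuillard and Fujiwara \cite[Theorem 1.4]{BF}, there is $C_1=C_1(g_0)\ge0$ such that, for $o\in X$ and every finite set $\Sigma\subset\Gamma$ containing the identity,
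\[ \lim_{j\to\infty}\frac1j\max_{\gamma\in \Sigma^j}d(o,\gamma o)\leq C_1+\frac12\max_{\gamma\in \Sigma^2}\cL_{g_0}(f_*\gamma). \]
Fix $p\in Y$ and take $\Sigma=\{\gamma:d(p,\gamma p)\leq L/2\}$. The right side is then at most $C_1+(1+\eps)L/2$. Subdividing a geodesic shows that each $\gamma$ is a product of at most $1+d(p,\gamma p)/(L/2-2D)$ elements of $\Sigma$. Applying this to the powers of $\gamma$ gives
\[ \cL_{g_0}(f_*\gamma)\leq\tau\cL_g(\gamma),\qquad\text{where }\ \tau=\frac{(1+\eps)L+2C_1}{L-4D}\in[1,1+C\tilde\eps]. \]
So $\tau^2g$ satisfies Hypothesis \ref{hyp}. Both conclusions follow from \eqref{stab} for this metric, after rescaling back to $g$.
\end{proof}

\section{Medians}\label{medians}

In this section we prove Proposition \ref{section}. Hypothesis \ref{hyp} is used only through the following standard consequence.

\begin{lem}\label{coarse}
There is $C_0$ such that $d(\tilde fx,\tilde fx')\leq d(x,x')+C_0$ for all $x,x'\in Y$.
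\end{lem}

\begin{proof}
Fix $p\in Y$ and put $o=\tilde fp$. The action of $\Gamma$ on the Gromov hyperbolic space $X$ is non-elementary. So there is a finite set $\Sigma\subset\Gamma$ with
$d(o,\gamma o)\leq\max_{s\in\Sigma}\cL_{g_0}(f_*(\gamma s))+C$
for all $\gamma$ \cite[Lemma 3.2]{CR}. By Hypothesis \ref{hyp}, this is at most $d(p,\gamma p)+C'$. The lemma follows by cocompactness.
\end{proof}

For a nonempty proper subset $E\subset X$, let $s_E(z)=d(z,X\setminus E)-d(z,E)$. This signed distance is 1-Lipschitz. We transfer it to $Y$ by averaging the two McShane extension formulas:
\[ \sigma_x(E)=\frac12\sup_{x'\in Y}\big[s_E(\tilde fx')-d(x,x')\big]+\frac12\inf_{x'\in Y}\big[s_E(\tilde fx')+d(x,x')\big]. \]
By Lemma \ref{coarse}, $|\sigma_x(E)-s_E(\tilde fx)|\leq C_0$. The function $x\mapsto\sigma_x(E)$ is 1-Lipschitz. Set $\sigma_x(\emptyset)=-\infty$ and $\sigma_x(X)=+\infty$. Then $\sigma_x(X\setminus E)=-\sigma_x(E)$ for all $E$.

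Suppose $E'$ contains $E$ and all points within distance $t\geq0$ of a point of $E$. Since $X$ is geodesic, $s_{E'}\geq s_E+t$, and hence
\begin{equation}\label{grow}
\sigma_x(E')\geq\sigma_x(E)+t .
\end{equation}

\begin{defn}
The \emph{median} at $x\in Y$ of a bounded Lipschitz function $\ell:X\to\R$ is
\[ m_x(\ell)=\inf\{a\in\R:\sigma_x(\{\ell\leq a\})\geq0\}. \]
\end{defn}

\begin{lem}\label{median}
Medians have the following properties.
\begin{enumerate}
\item $m_x(-\ell)=-m_x(\ell)$.
\item $m_x(\ell)=\ell(z)$ for some $z$ with $d(z,\tilde fx)\leq C_0+1$.
\item Let $a>m_x(\ell)$ and $d(x,x')\leq t$. If $\ell'\leq a'$ at all points within distance $t$ of $\{\ell\leq a\}$, then $m_{x'}(\ell')\leq a'$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a<m_x(\ell)$ we have $\sigma_x(\{\ell\leq a\})<0$. For $a>m_x(\ell)$ we have $\sigma_x(\{\ell< a\})>0$, by \eqref{grow} and because $\ell$ is Lipschitz. Taking complements gives (1). If $E$ contains the closed ball of radius $C_0+1$ about $\tilde fx$, then $\sigma_x(E)>0$. So $m_x(\ell)$ is at most the maximum of $\ell$ on this ball. By (1) it is at least the minimum, which proves (2). In (3), inequality \eqref{grow} gives
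$\sigma_{x'}(\{\ell'\leq a'\})\geq\sigma_x(\{\ell'\leq a'\})-t\geq\sigma_x(\{\ell\leq a\})\geq0$.
\end{proof}

For $v\in S_y$, define
\[ \ell_v(z)=\la\Theta_y(z),v\ra,\qquad u(x,v)=m_x(\ell_v),\qquad W(x,y)=n\int_{S_y}u(x,v)\,v\,dv .\]
By Lemma \ref{median}, $u$ is a $\Gamma$-invariant Lipschitz function on $Y\times T^1X$ which is odd in $v$. Write $\nabla u$ for its gradient along $S_y$, and $\partial_eu$ for its derivative along the horizontal lift of $e\in T_yX$.

The point of using a median is that its derivative involves only the level set on which it is attained.

\begin{lem}\label{derivative}
Suppose $u$ is differentiable at $(x,v)$, where $v\in S_y$. Then there is a probability measure $\nu$ on
$\mathcal S=\{(Z,H,k)\in\cJ_y:\la Z,v\ra=u(x,v)\}$
such that, at $(x,v)$ and for all $e\in T_yX$,
\[ uv+\nabla u=\int Z\,d\nu,\qquad\partial_eu=-\int\la He,v\ra\,d\nu,\qquad|d_xu|\leq\int k\,d\nu .\]
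\end{lem}

\begin{proof}
The set $\mathcal S$ is compact, and it is nonempty by Lemma \ref{median}(2). By the separation theorem for convex sets, it suffices to prove that
\begin{equation}\label{support}
\la\nabla u,w\ra+\partial_eu+s|d_xu|\leq\max_{\mathcal S}\big(\la Z,w\ra-\la He,v\ra+sk\big)
\end{equation}
for all $w\perp v$, $e\in T_yX$ and $s\geq0$.

Let $b$ exceed the right side, and put $u_0=u(x,v)$. Choose a smooth curve $v_r\in S_{y_r}$ through $v$ with horizontal velocity $e$ and vertical velocity $w$ at $r=0$. Choose a geodesic $x_r$ of speed $s$ from $x$ with $d_xu(\dot x_0)=s|d_xu|$. The left side of \eqref{support} is the derivative of $u(x_r,v_r)$ at $r=0$.

Let $t>0$ be small. Let $z_r$, $0\leq r\leq t$, be a geodesic of speed at most $s$ starting in $\{\ell_v\leq u_0+t^2\}$, and put $h(r)=\ell_{v_r}(z_r)$. Then $|h'|\leq C$. If $(Z,H,k)$ is the jet at $(y_r,z_r)$, then $h(r)=\la Z,v_r\ra$ and
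\[ h'(r)\leq\la Z,\nabla_rv_r\ra-\la H\dot y_r,v_r\ra+sk .\]
Since $\cJ$ is closed and bounded, there is $\eps>0$, independent of $t$ and of the geodesic $z_r$, such that $h'(r)<b$ whenever $r\leq\eps$ and $|h(r)-u_0|\leq\eps$.

If $h(0)\geq u_0-\eps/2$, it follows for small $t$ that $h(t)\leq u_0+t^2+bt$. If $h(0)<u_0-\eps/2$, the same bound holds for small $t$ because $|h'|\leq C$. Lemma \ref{median}(3) now gives $u(x_t,v_t)\leq u_0+t^2+bt$. This proves \eqref{support}.
\end{proof}

Condition \eqref{adm} will come from the following inequality of Poincar\'e type. This is where we need $u$ to be odd.

\begin{lem}\label{poincare}
Let $u$ be an odd Lipschitz function on $S^{n-1}$ with $\int u\,v\,dv=0$. Let $e$ be a unit vector, and write $v_e=\la v,e\ra$. Then
\[ \int u\,\la uv+\nabla u,e\ra\,v_e\,dv\leq\frac{1-\theta}2\int(u^2+|\nabla u|^2)\,v_e^2\,dv .\]
\end{lem}

\begin{proof}
The function $w=uv_e$ is even and has mean zero. Write $w=w_2+w'$, where $w_2$ is a spherical harmonic of degree 2 and $w'$ involves only degrees at least 4. We have $-\Delta v_e=(n-1)v_e$ and $-\Delta v_e^2=2nv_e^2-2$. Integrating by parts gives
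\begin{align*}
2\int u\,\la uv+\nabla u,e\ra\,v_e&=(n+2)\|w\|_2^2-\|u\|_2^2,\\
\int(u^2+|\nabla u|^2)\,v_e^2&=\|\nabla w\|_2^2-(n-2)\|w\|_2^2\geq(n+2)\|w_2\|_2^2+(3n+10)\|w'\|_2^2 .
\end{align*}
Here we used that the eigenvalues in degrees 2 and 4 are $2n$ and $4(n+2)$. Since $(1-\theta)(3n+10)\geq n+2$, it remains to show that $\theta(n+2)\|w_2\|_2^2\leq\|u\|_2^2$.

Write $w_2=\la Tv,v\ra$ with $T$ symmetric and trace-free. The moments of the sphere give
\[ \|w_2\|_2^2=\frac{2|T|^2}{n(n+2)},\qquad\|v_ew_2\|_2^2=\frac{2|T|^2+8|Te|^2}{n(n+2)(n+4)}, \]
and show that the part of $v_ew_2$ of degree 1 is $\frac2{n+2}\la Te,v\ra$. Let $p_3$ be its part of degree 3. Using $|Te|^2\leq\frac{n-1}n|T|^2$, we find
\[ \|p_3\|_2^2=\frac{2|T|^2+\frac{4n}{n+2}|Te|^2}{n(n+2)(n+4)}\leq\frac{3n}{(n+2)(n+4)}\|w_2\|_2^2 .\]
Since $u$ is orthogonal to linear functions, $\|w_2\|_2^2=\int up_3$. By the Cauchy--Schwarz inequality, $(n+2)\|w_2\|_2^2\leq\frac{3n}{n+4}\|u\|_2^2$. Finally, $\theta\leq\frac{n+4}{3n}$ by the choice of $\theta$.
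\end{proof}

\begin{proof}[Proof of Proposition \ref{section}]
By Lemma \ref{median}(2), the quantity $|W(x,y)-\Theta_y(\tilde fx)|$ is at most $n$ times the diameter of $\Theta_y(\overline B(\tilde fx,C_0+1))$. So (1) follows from parts (2) and (3) of Definition \ref{charts}.

Let $\mathcal E$ be the set of $(x,y)$ such that $u$ is differentiable at $(x,v)$ for almost every $v\in S_y$. It has full measure by the theorems of Rademacher and Fubini. For $(x,y)\in\mathcal E$, choose measures $\nu_v$ as in Lemma \ref{derivative}. By the measurable selection theorem we may take them measurable in $v$. Let $d\mu=d\nu_v\,dv$.

Differentiating under the integral gives $-\nabla_yW=A_\mu$. The coordinate functions of $\sqrt n\,v$ are orthonormal in $L^2(dv)$, so Bessel's inequality gives
\[ |d_xW|^2\leq n\int|d_xu|^2\,dv\leq nk_\mu^2 .\]
The left side of \eqref{adm} equals $\int u\la uv+\nabla u,e\ra v_e\,dv$. Moreover $\int|Z|^2d\nu_v\geq u^2+|\nabla u|^2$ by Jensen's inequality. Applying Lemma \ref{poincare} to $u-\la W,v\ra$ shows that $\mu$ satisfies \eqref{adm} up to an error $C|W||e|^2$.

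Now take a sequence in $\mathcal E$ which converges to a zero of $W$. A subsequence of the corresponding measures converges weakly, and the limit is admissible. This proves (2).
\end{proof}

\section{Conformal charts}\label{conformal}

In this section we prove Proposition \ref{determinant} in the setting of Theorem \ref{main}. For $g_1$ itself, the charts will be stereographic projections. Moving the center changes them by a M\"obius transformation, and this makes $A_\mu-I$ the product of a matrix with nonnegative symmetric part and a positive definite matrix.

We first give $X$ the metric $g_1$. Let $P>0$ be minus the Schouten tensor, viewed both as a bilinear form and as an endomorphism. We use the classical realization of a conformally flat manifold in the light cone of Minkowski space (see \cite{AD}; it expresses the flatness of the tractor connection \cite{BEG}). It provides smooth maps $\psi,\eta:X\to\R^{n+1,1}$, unique up to a Lorentz transformation, such that $\psi$ is an isometric immersion and
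\begin{gather}
\la\psi,\psi\ra=\la\eta,\eta\ra=0,\qquad\la\psi,\eta\ra=-1,\qquad\la\eta,d\psi\ra=0,\notag\\
\Hess\psi=g_1\,\eta+P\,\psi,\qquad d\eta=d\psi\circ P.\label{structure}
\end{gather}
Define $\alpha=\alpha(y,z)$, $\beta=\beta(y,z)$ and $Z=\Theta_y(z)$ by
\begin{equation}\label{stereo}
\alpha=-\la\eta(y),\psi(z)\ra,\quad\beta=-\la\psi(y),\psi(z)\ra,\quad\psi(z)=\alpha\big(\psi(y)+d\psi_y(Z)\big)+\beta\,\eta(y).
\end{equation}
The next lemma shows that $\alpha>0$, so that $Z$ is well defined. By the uniqueness of $(\psi,\eta)$, the construction is $\Gamma$-equivariant. For a vector $Z$, let
\[ V_Z\,e=\tfrac12|Z|^2e-\la Z,e\ra Z .\]

\begin{lem}\label{exact}
We have $\alpha\geq1+c\,d(y,z)^2$. The map $\Theta$ is a system of charts for $g_1$, and it satisfies
\[ \Theta_y^*\big(g_1(y)\big)=\alpha^{-2}g_1,\qquad H=I+V_ZP_y,\qquad\Theta_y(\exp_yw)=w+O(|w|^3). \]
\end{lem}

\begin{proof}
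All values of $\psi$ and $\eta$ lie in the same half of the light cone, so their mutual inner products are nonpositive. In particular $\alpha,\beta\geq0$. By \eqref{structure},
\[ \Hess_z\alpha=-\la\eta(y),\eta(z)\ra\, g_1+\alpha P\geq\alpha P,\qquad\Hess_z\beta=\alpha(z,y)\,g_1+\beta P .\]
At $z=y$ we have $\alpha=1$, $\beta=0$ and $d_z\alpha=d_z\beta=0$. Convexity gives $\alpha\geq1$. The two Hessian formulas then give $\alpha\geq1+c\,d(y,z)^2$ and $\beta\geq d(y,z)^2/2$.

Since $\psi(z)$ is null, $\beta=\alpha|Z|^2/2$. Thus
\begin{equation}\label{flat}
\psi(z)/\alpha=\psi(y)+d\psi_y(Z)+\tfrac12|Z|^2\eta(y).
\end{equation}
As functions of $z$, the two sides induce the metrics $\alpha^{-2}g_1$ and $|dZ|^2$. This proves the first identity. So $k=1/\alpha$, and part (3) of Definition \ref{charts} holds.

For $e'\in T_yX$ we have $\alpha\la Z,e'\ra=\la d\psi_y(e'),\psi(z)\ra$. At $z=y$ the Hessian in $z$ of the right side vanishes, which gives the third identity. Next differentiate in $y$ along $e$, keeping $e'$ parallel. By \eqref{structure}, the right side has derivative $-\alpha\la e,e'\ra-\beta\la Pe,e'\ra$, and $\alpha$ has derivative $-\alpha\la Pe,Z\ra$. Hence
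\[ -\nabla_eZ=e+\tfrac12|Z|^2Pe-\la Z,Pe\ra Z, \]
which is the second identity.

For part (1) of Definition \ref{charts}, it remains to bound $Z$. Let $[\,\cdot\,]$ denote the projection of the light cone to the sphere of null rays. Since $P$ is invertible, $[\eta]$ is a local diffeomorphism, so its image is open. This image is disjoint from that of $[\psi]$, because $\alpha>0$. Suppose $|\Theta_{y_j}(z_j)|\to\infty$. By cocompactness we may assume $y_j\to y$. Then \eqref{flat} gives $[\psi(z_j)]\to[\eta(y)]$, a contradiction.

Finally, on the closed unit ball about $y$ we have $|Z|^2=2\beta/\alpha\geq c^2d(y,z)^2$. As $\Theta_y$ is a local diffeomorphism, the image of this ball contains $B(0,c)$. Moreover $\Theta_y$ is injective. Indeed, if $\Theta_y(z)=\Theta_y(z')$, then $\psi(z)$ and $\psi(z')$ are proportional by \eqref{flat}, so $\beta(z,z')=0$ and $z=z'$. Hence $|Z|\geq c$ outside the unit ball, which proves part (2).
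\end{proof}

These identities hold approximately for nearby metrics, which need not be conformally flat.

\begin{lem}\label{perturb}
Let $\eps>0$. If $g_0$ is sufficiently $C^\infty$-close to $g_1$, then $(X,g_0)$ has a system of charts such that
\[ |H-I-V_ZP^0_y|\leq\eps|Z|^2\qquad\text{on }\cJ_y\text{ for all }y .\]
Here $P^0_y$ is $g_0$-symmetric and has the same eigenvalues as $P_y$. The bound on $|Z|$ is independent of $\eps$.
\end{lem}

\begin{proof}
Write $\Theta^1$ for the charts of Lemma \ref{exact}, $r$ for the $g_1$-distance from $y$ to $z$, and $\exp^i$ for the exponential map of $g_i$. Let $\iota_y:(T_yX,g_1)\to(T_yX,g_0)$ be the isometry which is positive and $g_1$-symmetric. Put $P^0=\iota P\iota^{-1}$. Fix a smooth cutoff function $\chi(r)$ which equals 1 for $r\leq1$ and 0 for $r\geq2$, and set
\[ \Theta_y(z)=\chi(r)\,\iota_y\Theta^1_y\big(\exp_y^1\,\iota_y^{-1}(\exp_y^0)^{-1}z\big)+(1-\chi(r))\,\iota_y\Theta_y^1(z). \]
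On $\{r\leq3\}$ this converges to $\Theta^1$ with all derivatives as $g_0\to g_1$. It also satisfies $\Theta_y(z)=(\exp_y^0)^{-1}z+O(r^3)$. Parts (1) and (2) of Definition \ref{charts} follow, with uniform constants.

Compute jets with respect to $g_0$, and consider
\[ E_1=H-I-V_ZP_y^0,\qquad E_2=\alpha^2\,\Theta_y^*\big(g_0(y)\big)-g_0 .\]
By the expansion above, $E_1$ and $E_2$ vanish on the diagonal together with their first derivatives. By Lemma \ref{exact}, they tend to zero in $C^2$ on $\{r\leq3\}$ as $g_0\to g_1$. On $\{r\geq2\}$ they tend to zero uniformly, because there $\Theta=\iota\Theta^1$ and the jets of $\Theta^1$ are bounded. Therefore
\[ |E_1|+|E_2|\leq o(1)\min(1,r^2)\qquad\text{as }g_0\to g_1 .\]
The bound on $E_2$, together with $\alpha\geq1+cr^2$, gives part (3) of Definition \ref{charts}. The bound on $E_1$, together with part (2), gives the stated inequality for all jets. It passes to the closure $\cJ$.
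\end{proof}

We will use the following elementary fact here and in the next two sections. If the symmetric part $A^s$ of a real matrix $A$ is positive definite, then
\begin{equation}\label{sym}
\det A\geq\det A^s .
\end{equation}
Indeed, one reduces to the case $A^s=I$, and a skew-symmetric matrix has purely imaginary eigenvalues.

\begin{proof}[Proof of Proposition \ref{determinant} for Theorem \ref{main}]
Use the charts of Lemma \ref{perturb}. For admissible $\mu$, define
\[ M_\mu e=n\int\la V_Ze,v\ra\,v\,d\mu .\]
Condition \eqref{adm} says precisely that
\begin{equation}\label{Mpos}
\la M_\mu e,e\ra\geq\frac{\theta n}2\int|Z|^2\la v,e\ra^2\,d\mu\qquad\text{for all }e .
\end{equation}
Thus $M_\mu^s\geq0$ and $\tr M_\mu\geq\theta nQ_\mu/2$. Let $p>0$ be a lower bound for the eigenvalues of $P$. By \eqref{sym},
\[ \det(I+M_\mu P^0)=\det\big(I+(P^0)^{1/2}M_\mu(P^0)^{1/2}\big)\geq1+\tr(P^0M_\mu^s)\geq1+\frac{\theta np}2Q_\mu .\]
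Lemma \ref{perturb} gives $|A_\mu-I-M_\mu P^0|\leq n\eps Q_\mu$. All these matrices are bounded independently of $\eps\le 1$. Hence $\det A_\mu\geq1+(\theta np/2-C\eps)Q_\mu$. Since $k_\mu\leq1$, it suffices to take $\eps$ small.
\end{proof}

\section{Pinched metrics}\label{pinchedsection}

In this section we prove Proposition \ref{determinant} in the setting of Theorem \ref{pinched}. Rescale so that the curvature lies in $[-4,-1]$, and recall that $\theta=1/2$. We imitate the Poincar\'e ball model. For $z=\exp_y(r\omega)$ with $\omega\in S_y$, put
\[ t=\tanh(r/2),\qquad\Theta_y(z)=2t\omega,\qquad\kappa=\frac{2t^2}{1+t^2} .\]
Since $t=|Z|/2$, both $t$ and $\kappa$ are functions on $\cJ$ with values in $[0,1]$.

\begin{lem}\label{pinchedjets}
The map $\Theta$ is a system of charts. On $\cJ$ we have $k^2\leq1-\kappa$ and $H=I+\frac12V_Z+E$, where $E$ is symmetric and $0\leq E\leq2\kappa I$.
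\end{lem}

\begin{proof}
The map is smooth because $2\tanh(r/2)/r$ is a smooth even function of $r$. Its radial derivative in $z$ is $1-t^2$. By Rauch's theorem, its derivative along spheres has norm at most $2t/\sinh r=1-t^2$. So $k^2=(1-t^2)^2\leq1-\kappa$.

Let $U$ be the Hessian of $d(\cdot,z)$ at $y$. Then $H=1-t^2$ on $\R\omega$, and $H=2tU$ on $\omega^\perp$. By Hessian comparison, on $\omega^\perp$ we have
\[ \coth r\leq U\leq2\coth2r=\coth r+\tanh r .\]
The formula for $H$ follows because $2t\coth r=1+t^2$ and $2t\tanh r=2\kappa$. The conditions of Definition \ref{charts} are now immediate.
\end{proof}

\begin{lem}\label{scalar}
For $s,t\in[0,1]$, the quantity $\varphi=\kappa(s-s^2)-\frac12t^2s^2$ satisfies
\[ \varphi\leq\kappa/5\qquad\text{and}\qquad\varphi\leq s-\tfrac32s^2+\tfrac9{16}s^5 .\]
\end{lem}

\begin{proof}
We have $t^2=\kappa/(2-\kappa)\geq\max(\kappa/2,\,2\kappa-1)$. Thus $\varphi\leq\kappa(s-\frac54s^2)\leq\kappa/5$. Replacing $t^2$ by this maximum bounds $\varphi$ by a piecewise linear function of $\kappa$. Its values at the vertices $\kappa=0,\frac23,1$ are $0$, $\frac23s-\frac56s^2$ and $s-\frac32s^2$. So the second claim reduces to
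\[ \tfrac32s\leq\tfrac9{16}s^4+1\qquad\text{and}\qquad\tfrac23s\leq\tfrac9{16}s^4+\tfrac13 .\]
Both follow from the inequality of arithmetic and geometric means, after splitting the constant into three equal terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{determinant} for Theorem \ref{pinched}]
Let $\mu$ be admissible, and put $\bar\kappa=\int\kappa\,d\mu$. Let $\Pi$ be an orthogonal projection of $T_yX$, and put $s=|\Pi v|$. Since $\|E-\kappa I\|\leq\kappa$, we have $\la E\Pi v,v\ra\geq\kappa(s^2-s)$. Lemma \ref{pinchedjets} and \eqref{Mpos} therefore give
\begin{equation}\label{trace}
\tr\big(\Pi(I-A_\mu)\big)\leq n\int\varphi\,d\mu .
\end{equation}

Let $a_i$ be the positive eigenvalues of $I-A_\mu^s$. Take for $\Pi$ the projection to the sum of their eigenspaces. The first bound of Lemma \ref{scalar} gives $\sum a_i\leq n\bar\kappa/5$.

Next take $\Pi$ of rank one. Then $\int s^2dv=1/n$ and $\int s^5dv=\frac8{(n+1)(n+3)}\int s\,dv$. With $c_n=n\int s\,dv$, the second bound gives
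\[ a_i\leq c_n\Big(1+\frac9{2(n+1)(n+3)}\Big)-\frac32 .\]
For $n=3,\dots,8$ the values of $c_n$ are $\frac32$, $\frac{16}{3\pi}$, $\frac{15}8$, $\frac{32}{5\pi}$, $\frac{35}{16}$, $\frac{256}{35\pi}$. The right side is largest for $n=8$, where it is less than $0.94$. So $A_\mu^s$ is positive definite, and \eqref{sym} gives $\det A_\mu\geq\prod(1-a_i)>0$.

The function $a\mapsto-\log(1-a)/a$ is increasing. It is less than $2.02$ at $a=0.8$ and less than $3$ at $a=0.94$. Recall also that $k_\mu^2\leq1-\bar\kappa$. We distinguish two cases.

If $\bar\kappa\leq1/2$, then $a_i\leq n\bar\kappa/5\leq0.8$. Hence $\det A_\mu\geq e^{-0.404\,n\bar\kappa}$, while $k_\mu^n\leq e^{-0.5\,n\bar\kappa}$.

If $\bar\kappa\geq1/2$, then $\det A_\mu\geq e^{-0.6\,n\bar\kappa}$, while $k_\mu^n\leq e^{-(\log2)\,n\bar\kappa}$.

In both cases $\det A_\mu\geq e^{0.09\,n\bar\kappa}k_\mu^n$. Since $\bar\kappa\geq Q_\mu/4$, this completes the proof.
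\end{proof}

\section{Equality of volumes}\label{volumesection}

This section is independent of the preceding ones. Together with Theorems \ref{main} and \ref{pinched}, it proves Corollary \ref{rigidity}.

\begin{prop}\label{volume}
Let $f:M_1\to M_2$ be a homotopy equivalence of closed negatively curved manifolds which preserves the marked length spectrum. Then $\Vol(M_1)=\Vol(M_2)$.
\end{prop}

We first consider a single closed negatively curved $n$-manifold. Let $\cG$ be the manifold of oriented geodesics in its universal cover, and let $\lambda$ be the Liouville measure on $\cG$. Write $c^\pm$ for the endpoints of $c\in\cG$, and $b_\xi$ for a Busemann function centered at $\xi$. Put $\Delta(\xi,\xi')=\min(b_\xi+b_{\xi'})$. For nearby geodesics $c$ and $\hat c$, the cross ratio
\[ \delta(c,\hat c)=\Delta(c^+,c^-)+\Delta(\hat c^+,\hat c^-)-\Delta(c^+,\hat c^-)-\Delta(\hat c^+,c^-) \]
does not depend on the normalization of the Busemann functions.

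Choose a base point on each geodesic, continuously. Tangent vectors to $\cG$ at $c$ are normal Jacobi fields, which we record by their initial data $(J,J')$ at the base point. Let $U^\pm>0$ be the Hessian of $b_{c^\pm}$ on the normal space there. Set
\[ G=(U^++U^-)^{-1},\qquad a^\pm=J'\pm U^\pm J,\qquad q_c(J,J')=\la Ga^+,a^-\ra .\]
The quadratic form $q_c$ is continuous in $c$ and has signature $(n-1,n-1)$. The next lemma is a form of the known relation between the cross ratio and the symplectic structure \cite{Otal92,Ham}.

\begin{lem}\label{expansion}
In any chart of $\cG$, we have $\delta(c,\hat c)=q_c(\hat c-c)+o(|\hat c-c|^2)$, locally uniformly.
\end{lem}

\begin{proof}
Let $\Sigma$ be the exponential image of the normal space of $c$ at its base point, with normal coordinates $w$. Let $(J,J')$ represent $\hat c-c$, and put $\eps=|\hat c-c|$. Busemann functions are $C^2$, and their Hessians depend continuously on the point and on the center \cite{HI}. At the point where $\hat c$ crosses $\Sigma$, the gradients of $b_{\hat c^\pm}|_\Sigma$ are $\mp J'+O(\eps^2)$. So for $|w|=O(\eps)$, up to additive constants and errors $o(\eps^2)$,
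\[ b_{c^\pm}(w)=\tfrac12\la U^\pm w,w\ra,\qquad b_{\hat c^\pm}(w)=\tfrac12\la U^\pm w,w\ra\mp\la a^\pm,w\ra .\]
Each of the four minima in $\delta$ is attained along a whole geodesic, which crosses $\Sigma$ near $w=0$. By strict convexity near $w=0$, the crossing point has $|w|=O(\eps)$. Minimizing the four quadratic functions gives, up to $o(\eps^2)$,
\[ \delta=\tfrac12\la Ga^+,a^+\ra+\tfrac12\la Ga^-,a^-\ra-\tfrac12\la G(a^+-a^-),a^+-a^-\ra=\la Ga^+,a^-\ra .\qedhere\]
\end{proof}

Fix a visual measure $\nu$ on the boundary at infinity. We use the absolute continuity of the stable and unstable foliations, with continuous Jacobians \cite[Chapter III]{Mane}, in the following form. There are positive continuous functions $j^\pm$ on $\cG$ with two properties.

First, let $\phi$ be a $C^1$ map from an open subset of $\R^{n-1}$ to $\cG$ such that $a^\pm\circ d\phi$ is invertible. Then the endpoint map $\phi^\pm$ is locally injective, and it pulls $\nu$ back to the measure with density
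$\rho^\pm=j^\pm|\det(a^\pm\circ d\phi)|$.
Second, $\lambda=\Lambda\,\nu\otimes\nu$, where $\Lambda=\det G/(j^+j^-)$.

If $\phi^*q$ is positive definite, then both maps $a^\pm\circ d\phi$ are invertible, and \eqref{sym} gives
\begin{equation}\label{KM}
\det(\phi^*q)\leq\Lambda\,\rho^+\rho^- .
\end{equation}
Let $\cG_x$ be the sphere of geodesics through a point $x$. The form $q$ does not depend on the base points, by Lemma \ref{expansion}, and $a^+=a^-$ on $T\cG_x$ when the base point is $x$. So $q$ is positive definite on $\cG_x$, and \eqref{KM} is an equality for maps into $\cG_x$. The form $q$ plays the role of the pseudo-metric of Kim and McCann \cite{KMc}. The first step below is Minty's argument, as used in optimal transport in \cite{MPW}.

\begin{proof}[Proof of Proposition \ref{volume}]
Use the boundary map of $f$ to identify the two boundaries, and hence the spaces of geodesics $\cG_1$ and $\cG_2$. This identification is a priori only a homeomorphism. Since the marked length spectra agree, the cross ratios agree, and the identification lifts to an equivariant time-preserving conjugacy of the geodesic flows \cite{Otal92,Ham}. The total mass of $\lambda_i\otimes dt$ on $T^1M_i$ is $\Vol(S^{n-1})\Vol(M_i)$. By symmetry, it therefore suffices to show that $\lambda_1\leq\lambda_2$.

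Fix $x\in\tilde M_1$ and $c_0\in\cG_x\subset\cG_1$. Choose coordinates $(p,p')\in\R^{n-1}\times\R^{n-1}$ on $\cG_2$ near $c_0$, in which $q_2=|dp|^2-|dp'|^2$ at $c_0$. Let $c,\hat c\in\cG_x$ be close to $c_0$, with coordinates $(p,p')$ and $(\hat p,\hat p')$. Applying Lemma \ref{expansion} to both metrics gives
\[ C^{-1}|\hat c-c|_{\cG_1}^2\leq\delta(c,\hat c)\leq2|\hat p-p|^2-\tfrac12|\hat p'-p'|^2 .\]
So $p$ is injective on a compact neighborhood of $c_0$ in $\cG_x$. Let $E\subset\R^{n-1}$ be the image of this neighborhood. The inverse of $p$ is Lipschitz both as a map $\phi_1:E\to\cG_x\subset\cG_1$ and as a map $\phi_2:E\to\cG_2$.

A Lipschitz map agrees with a $C^1$ map outside a set of arbitrarily small measure. Also, $\phi_1$ sends null sets and its critical set to null sets of $\cG_x$. So the neighborhood is covered, up to a null set, by the images of countably many Borel sets $E'\subset E$ with the following properties. On $E'$, the maps $\phi_1$ and $\phi_2$ agree with $C^1$ maps into $\cG_x$ and $\cG_2$, the derivative $d\phi_1$ is injective, and every point of $E'$ is a density point.

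Lemma \ref{expansion} gives $\phi_1^*q_1=\phi_2^*q_2$ on $E'$, and this form is positive definite. Subdividing $E'$, we may assume that the endpoint maps of both $C^1$ extensions are injective near $E'$. Thus the endpoint maps of $E'$ pull both $\nu_1$ and $\nu_2$ back to measures with positive densities $\rho_1^\pm$ and $\rho_2^\pm$.

The forward endpoint map is a bijection from $\cG_x$ to the boundary, and it carries the Lebesgue class to the class of $\nu_1$. Letting $c_0$ vary, we conclude that $\nu_1=h\nu_2$ for a Borel function $h$. Then $\rho_1^\pm=h(c^\pm)\rho_2^\pm$ almost everywhere on each $E'$. By \eqref{KM} and its equality case,
\[ \Lambda_1\rho_1^+\rho_1^-=\det(\phi_1^*q_1)=\det(\phi_2^*q_2)\leq\Lambda_2\rho_2^+\rho_2^- .\]
Hence $\Lambda_1(c)h(c^+)h(c^-)\leq\Lambda_2(c)$ for almost every $c\in\cG_x$. Since $x$ was arbitrary, this holds $\lambda_1$-almost everywhere. But
\[ \lambda_1=\frac{\Lambda_1(c)h(c^+)h(c^-)}{\Lambda_2(c)}\,\lambda_2 ,\]
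so $\lambda_1\leq\lambda_2$.
\end{proof}

\end{document}
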